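\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\rg}{\mathring}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\title[Mean-field exponents under shear]{Mean-field Critical Exponents of the Sheared Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider the stochastic Ginzburg-Landau equation for a scalar order parameter transported by a uniform shear flow in dimension $d\ge3$. At rest the three-dimensional critical point is expected to have the anomalous Ising exponents. A prediction going back to Onuki and Kawasaki says that shear replaces them by those of mean-field theory. For weak coupling we prove three of these laws: the susceptibility diverges like $(m_c-m)^{-1}$, the critical isotherm behaves like $h^{1/3}$, and the critical magnetisation relaxes like $t^{-1/2}$. For the spontaneous magnetisation we obtain the mean-field upper bound.
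\end{abstract}
\maketitle

\section{Introduction}

Critical points are very sensitive to external driving. Near a continuous phase transition the dominant fluctuations are large and slow, so even a weak flow deforms them before they relax. In 1979 Onuki and Kawasaki \cite{OK} concluded from a renormalisation group calculation that steady shear changes the universality class of a three-dimensional critical fluid to that of mean-field theory; see \cite{BGB} for experiments. For a non-conserved order parameter the same is predicted in all dimensions above two \cite{NMS,IN}. We are not aware of a mathematical proof.

We work with the standard equation for such an order parameter, model A of \cite{HH}, in a Couette flow:
\begin{equation}\label{gl}
\partial_t\phi+x_2\,\partial_1\phi=\tfrac12\Delta\phi+m\phi-\lambda\phi^3+h+\varrho*\xi,\qquad x\in\R^d,\quad d\ge3 .
\end{equation}
Here $\xi$ is space-time white noise and $\varrho\in C_c^\infty(\R^d)$ is a microscopic cutoff. The parameter $-m$ plays the role of the temperature, $h$ is an external field, and $\lambda>0$ is the coupling constant. For every sufficiently small fixed $\lambda$ we construct a critical value $m_c$ and establish the following.
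\begin{itemize}
\item[A)] At $m=m_c$ the magnetisation decays like $t^{-1/2}$ if $h=0$, and is of order $h^{1/3}$ at large times if $h>0$ (Theorem~\ref{crit}).
\item[B)] As $m\uparrow m_c$ the susceptibility is of order $(m_c-m)^{-1}$. For $m>m_c$ the magnetisation at large times is at most of order $(m-m_c)^{1/2}$ (Theorem~\ref{near}).
\end{itemize}

For short-range Ising and $\phi^4$ models in equilibrium, mean-field exponents are known in dimensions $d>4$. The proofs use reflection positivity and correlation inequalities \cite{Aiz,Fro,AF} or the lace expansion \cite{Sak}. For $d=4$ see \cite{BBS,ADC}, and for the near-critical Glauber dynamics see \cite{BD}. All these works rely on the Gibbs measure. Equation \eqref{gl} is irreversible, and no formula for its stationary states is available.

The heuristic reason for the prediction is simple. Under shear a point source spreads over a distance $t^{3/2}$ along the flow and $t^{1/2}$ across it \cite{Kol}. The noise is therefore averaged as if the dimension were
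\[
D=d+2,
\]
and $D>4$ for $d\ge3$. We measure distances with the inverse square root of the second moment tensor, the anisotropic rescaling used for shear flows in \cite{MT}.

The main task is to control the equation linearised around an arbitrary solution for arbitrarily long times. This is a directed polymer in a potential generated by the solution itself, and we have to show that it stays in weak disorder, cf.\ \cite{Bol}. Several of our tools are borrowed. Fluctuations are estimated with the Clark-Ocone formula as in \cite{CKNP}. Higher derivatives are summed over dyadic intervals as in the extension theorem for rough paths \cite{Ly}. The averaged propagator is treated by an induction on scales in the spirit of \cite{BK}, with a level set argument going back to Hal\'asz \cite{Hal}. The parameter $m$ is tuned scale by scale as in \cite{BS}.

The new element is an induction whose hypotheses are uniform in the initial data and allow the loss of a small power of $t$. Uniformity lets us condition on the past without losing moments, and the loss is harmless because $D>4$. We recover it by expanding around the solution with zero data. In this expansion the quadratic term is small by symmetry, and the cubic term has a favourable sign.

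Section~2 introduces the norms. Sections~3 and~4 treat the critical point and its neighbourhood, and Section~5 lists what remains open. Two elementary lemmas are proved in the Appendix.

\section{Sheared kernels}

Let $S_tx=x+tx_2e_1$, $x_\perp=(x_2,\dots,x_d)$ and $\jb t=\max\{1,t\}$. The fundamental solution of $\partial_t+x_2\partial_1-\frac12\Delta$ is $P_t(x-S_ty)$, where $P_t$ is the centred Gaussian density with covariance $C_t=\int_0^tS_uS_u^T\dd u$. Put
\[
\eta_t=C_t^{-1/2},\qquad\text{so that}\quad \det\eta_t=t^{-d/2}(1+t^2/12)^{-1/2}.
\]
The function $u\mapsto|S_u^Tk|^2$ is a non-negative quadratic polynomial. Comparing its integrals over $[a,a+s]\subset[0,t]$ and over $[0,t]$ gives
\begin{equation}\label{eta}
c\,(s/t)^{3/2}|\eta_sx|\le|\eta_tS_ax|\le\min\{1,C(s/t)^{1/2}\}\,|\eta_sx| .
\end{equation}
We fix a small $\eps>0$ and use the weight $\omega_t(x)=\exp(\jb t^{-\eps}|\eta_tx|)$.

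\begin{definition}
A kernel of duration $t$ with $k$ legs is a measurable function $K(x;y_1,\dots,y_k)\ge0$ which is invariant under $(x,y_i)\mapsto(x+S_ta,y_i+a)$ for all $a\in\R^d$. If $k=1$ we write $K(x)=K(x;0)$, call $\int K$ the mass, and set
\[
\|K\|=\int\omega_tK+\frac{t^{1/2}\|K^{(2)}\|_\infty+t^{(d-1)/2}\|K^{(\perp)}\|_\infty}{\jb t^{\eps}}
+\frac{\|K\|_\infty}{\jb t^{2\eps}\det\eta_t},
\]
where $K^{(2)}$ and $K^{(\perp)}$ are the marginals in $x_2$ and $x_\perp$. If $k>1$, then $\|K\|$ is the largest norm obtained by integrating out all legs but one.
\end{definition}

Note that $\sup_t\|P_t\|<\infty$. Kernels are composed by inserting kernels of a common duration into the legs of another one, and the durations add. For one leg the composition is $K\star K'=K*(K'\circ S_{-t})$, where $t$ is the duration of $K$. We write $\varrho_z=\varrho(\cdot-z)$.

\begin{proposition}\label{alg}
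Let $K$ have duration $t$.
\begin{enumerate}
\item If $K$ is composed of boundedly many kernels and $\Pi$ is the product of their norms, then $\|K\|\le C\Pi$.
\item If $K$ has one leg, then $\|(K|\varrho_z|)(x)\|_{L^2(\mathrm dz)}\le C\jb t^{\eps-5/4}\|K\|$.
\item If $K=K_1\star\dots\star K_N$ with durations $t_j$ and $t_1\ge t/2$, then
\[
\|K\|\le C\|K_1\|\prod_{j\ge2}\Big(\int K_j+C(t_j/t)^{1/2}\|K_j\|\Big),
\]
with $C$ independent of $N$.
\item For every $R$ there is an $N$ with the following property. If $K$ is composed of $N$ layers of equal duration, then $\int\omega_t(x-S_ty_i)^RK\dd y_1\cdots\mathrm dy_k\le C_R\Pi$ for all $i$. If moreover $k=1$, then $K\le C_R\Pi\,\jb t^{2\eps}\det\eta_t\,\omega_t^{-R}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Integrating out legs replaces side branches by their masses, so it suffices to consider one leg. By \eqref{eta} the weight of the total displacement is at most $\prod_j\omega_{t_j}^{\theta_j}$, where $\theta_j=\min\{1,C(t_j/t)^{1/2}\}$. The maps $S_a$ preserve the volume and $x_\perp$. Hence each supremum norm of a composition is bounded by that of the longest factor times the masses of the others. This gives (1) and the first part of (4). It also gives (3), because $\omega^\theta\le1+\theta\omega$.

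For the second part of (4), split $K$ into two halves with weights $\omega'$ and $\omega''$. Use $\omega_t^R\le(\omega')^{2R}+(\omega'')^{2R}$ and estimate the unweighted half in $L^\infty$. Finally, (2) follows from Young's inequality, with $\|K\|_{L^2}^2\le\|K\|_{L^1}\|K\|_\infty$ for $t\ge1$ and $D\ge5$.
\end{proof}

The next lemma says that the norm of a long composition does not remember the norm of its factors. Its proof is in the Appendix.

\begin{lemma}\label{clt}
For every $A$ there is an integer $L=L(A,d,\eps)$ with the following property. If $f$ is an even kernel of mass one and duration $\sigma\ge1$ with $\|f\|\le A$, then $\|f^{\star L}\|\le4d+3$.
\end{lemma}

\section{The critical case}

Let $(\F_t)$ be the filtration of $\xi$ and $\E_s=\E[\,\cdot\,|\F_s]$. Initial data are continuous functions of at most polynomial growth. Pass to the coordinates $S_{-t}x$ and subtract the stochastic convolution, which is smooth in $x$. On bounded time intervals \eqref{gl} then becomes a uniformly parabolic equation with a one-sided Lipschitz nonlinearity. It is therefore standard, cf.\ \cite{DZ,Nua}, that \eqref{gl} has a unique global solution, which obeys the comparison principle and depends smoothly on the data, the parameters and the noise.

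The equation is invariant in law under time shifts, under $x\mapsto x+S_ta$ and under $x\mapsto-x$. For $h=0$ it is also invariant under $\phi\mapsto-\phi$.

For $I=[s,t]$ let $\Phi_I$ be the random map $\phi(s)\mapsto\phi(t)$, and let $\Phi^k_I$ be its $k$-th derivative at $\phi(s)$. We write $G=\Phi^1$ and $H=\Phi^2$, and identify these operators with their integral kernels. With $D_{r,z}$ denoting the Malliavin derivative,
\begin{gather}
0\le G_{s,t}(x;y)\le e^{m(t-s)}P_{t-s}(x-S_{t-s}y),\label{fk}\\
H_{s,t}(f,g)=-6\lambda\int_s^tG_{u,t}\big[\phi(u)\,G_{s,u}f\,G_{s,u}g\big]\dd u,\label{H}\\
D_{r,z}\phi(t)=G_{r,t}\varrho_z,\qquad\partial_h\Phi_{s,t}=\int_s^tG_{u,t}1\dd u .\label{mal}
\end{gather}
A ring marks objects belonging to the solution $\rg\phi$ with $\rg\phi(0)=0$ and $h=0$. The response kernel, its mass, and the maximal magnetisation at $h=0$ are
\[
R_t=\E\rg G_{0,t},\qquad n(t)=\int R_t,\qquad M(t)=\sup_{\phi(0)}|\E\phi(t,0)| .
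\]
By the Markov property $M$ is non-increasing.

\begin{theorem}\label{crit}
Let $d\ge3$, $\varrho\in C_c^\infty(\R^d)$, and let $\eps>0$ be sufficiently small. There are $\lambda_0,C>0$ such that for every $\lambda\in(0,\lambda_0]$ there exists $m_c$, with $|m_c|\le C\lambda^{1/2}$, for which the following holds at $m=m_c$.

The magnetisation satisfies
\begin{equation}\label{decay}
\tfrac12(\lambda t)^{-1/2}\le M(t)\le4(\lambda t)^{-1/2}\qquad\text{for all }t>0 .
\end{equation}
If $0<h\le1$ and $t\ge4(\lambda h^2)^{-1/3}$, then for all initial data and all $x$
\begin{equation}\label{iso}
\tfrac13(h/\lambda)^{1/3}\le\E\phi(t,x)\le2(h/\lambda)^{1/3}.
\end{equation}
Furthermore, $|n(t)-1|\le C\lambda^{1/2}$ and $\|R_t\|\le C$ for all $t>0$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Without shear and for $d=3$, the exponents $1/2$ in \eqref{decay} and $1/3$ in \eqref{iso} are expected to be replaced by approximately $0.26$ and $0.21$.
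\item Any non-zero shear rate can be reduced to \eqref{gl} by scaling.
\item The bound on $\|R_t\|$ shows that the response spreads over distances $t^{3/2}$ along the flow and $t^{1/2}$ across it, up to factors $t^{C\eps}$. There is no such loss in \eqref{decay} and \eqref{iso}.
\end{enumerate}
\end{remark}

We divide the argument into five steps.
\begin{enumerate}
\item Subsection~\ref{s1} sets up an induction on the time horizon.
\item Subsection~\ref{s2} shows that $G$ and $H$ are concentrated around their means.
\item Subsection~\ref{s3} removes the loss $t^\eps$ for the solution $\rg\phi$.
\item Subsection~\ref{s4} expands general solutions around $\rg\phi$ and closes the induction.
\item Subsection~\ref{s5} selects $m_c$, and subsection~\ref{s6} deduces the theorem.
\end{enumerate}

\subsection{The induction hypothesis}\label{s1}

Put
\[
\ell(t)=(\lambda t)^{1/2},\qquad h_t=\frac8{t\,\ell(t)},\qquad\mu=|m|+\lambda .
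\]
An $L^q$ \emph{majorant} of a random kernel $F$ is a kernel which dominates $\|F(x;y_1,\dots,y_k)\|_{L^q(\Omega)}$ for all data and fields under consideration. We write $\|F\|_q$ for the infimum of the norms of such majorants. For a random field, $\|F\|_q=\sup_x\|F(x)\|_{L^q(\Omega)}$.

A majorant of $\Phi^k_{0,t}$ which is valid for all data and all $|h|\le h_t$ is called \emph{uniform}. It also bounds $\Phi^k_{s,s+t}$ conditionally on $\F_s$. By the inequalities of Minkowski and H\"older, Proposition~\ref{alg} extends to random kernels. When uniform majorants are composed over consecutive intervals, conditioning replaces H\"older's inequality and no integrability is lost.

For a small $\delta>0$ we consider the condition
\begin{equation}\tag{M$_T$}
|\log n(t)|\le\delta\qquad\text{for }t\le T .
\end{equation}
Our aim is to show that it implies, for all $t\le T$, all data and all $|h|\le h_t$,
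\begin{equation}\tag{H$_T$}
\|G_{0,t}\|_{400}\le K_*\jb t^\eps,\qquad\|H_{0,t}\|_{200}\le K_*\ell(t)\jb t^\eps,\qquad|\E\phi(t,x)|\le\frac4{\ell(t)} .
\end{equation}
The constant $K_*$ comes from the next lemma, which is proved in the Appendix.

\begin{lemma}\label{short}
There are $c_0,K_*>0$ such that \textup{(H$_T$)} holds for $T=c_0/\mu$. For $t\le c_0/\mu$ one has $M(t)\ge1/(2\ell(t))$. For these $t$, all $k\ge1$ and all $q<\infty$, uniformly,
\[
\|\Phi^k_{0,t}\|_q\le C_{k,q}\,\ell(t)^{k-1},\qquad
\Big\|\Big(\iint\|D_{r,z}\Phi^k_{0,t}\|_{L^q(\Omega)}^2\dd z\dd r\Big)^{1/2}\Big\|\le C_{k,q}\,\ell(t)^k .
\]
\end{lemma}

\begin{proposition}\label{main}
If $\eps$, $\delta$ and $\mu$ are chosen sufficiently small, in this order, then \textup{(M$_T$)} implies \textup{(H$_T$)} for every $T$.
\end{proposition}

By Lemma~\ref{short} and induction, we may assume (M$_T$) and (H$_{T/2}$) until the end of subsection~\ref{s4}. All times lie in $[0,T]$. Constants $C$ may depend on $d$, $\varrho$ and $\eps$, but not on $\delta$, $\lambda$, $m$ or $T$.

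For quantities of duration $t$ we write $A\preceq B$ if $A\le C\jb t^{C'\eps}B$ with $C'$ depending only on $d$. Finitely many such exponents occur, and we fix $\eps$ so that always $C'\eps\le1/100$.

\begin{lemma}\label{unif}
Uniformly in the data and in $|h|\le h_t$, one has $|\E\phi(t,x)|\le6/\ell(t)$ and
\[
\|\partial_h^j\Phi^k_{0,t}\|_{400/(j+k)}\preceq t^j\ell(t)^{j+k-1},\qquad1\le j+k\le4 .
\]
For fixed $R$ the majorants of $\Phi^k$ can be chosen so that the bound persists with the weight $\omega_t^R$ on any one leg. The majorant of $G$ can be chosen $\preceq\det\eta_t\,\omega_t^{-R}$ pointwise.
\end{lemma}

\begin{proof}
The first claim follows from the Markov property at time $t/2$. The bounds for $G$ and $H$ follow from the chain rule for two halves.

Let $k\in\{3,4\}$, and bisect $I=[0,t]$ repeatedly until the lengths are at most one. Iterating the chain rule gives
\begin{equation}\label{dyad}
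\Phi_I^k=\sum_JG_{>J}\;\mathcal C^k_J\big(G_{<J}\,\cdot\,,\dots,G_{<J}\,\cdot\,\big).
\end{equation}
Here $J$ runs through the intervals of all generations, and $G_{<J}$ and $G_{>J}$ belong to the parts of $I$ before and after $J$. In the last generation $\mathcal C_J^k=\Phi_J^k$. Otherwise $\mathcal C_J^k$ consists of those terms of the chain rule for the two halves of $J$ which contain only derivatives of order less than $k$.

By Lemma~\ref{short} and induction on $k$, we have $\|\mathcal C_J^k\|_{400/k}\preceq\ell(|J|)^{k-1}$. A generation of length $\sigma$ therefore contributes $\preceq(t/\sigma)\ell(\sigma)^{k-1}\le\ell(t)^{k-1}$. The number of generations is logarithmic in $t$.

By \eqref{mal}, a derivative in $h$ adds a leg at an intermediate time and an integration over that time. The last two assertions follow from Proposition~\ref{alg}(4).
\end{proof}

\subsection{Concentration estimates}\label{s2}

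For a random variable $F$ put
\[
[F]_s=\big\|(\E_s|F|^{100})^{1/100}\big\|_{L^{200}(\Omega)}.
\]
For a random kernel belonging to $I=[s,t]$, let $\|F\|_*$ be defined like $\|F\|_q$, with $[\,\cdot\,]_s$ in place of the $L^q$ norm. Then $\|F\|_{100}\le\|F\|_*$.

\begin{proposition}\label{conc}
Consider either $\rg\phi$ alone, or all solutions starting at time $0$ with $|h|\le h_\tau$. For $I\subset[0,\tau]$,
\begin{align*}
\|G_I-\E G_I\|_*&\le C\lambda^{1/2}\Big(1+\sup_{J\subset I}\|G_J\|_*\Big),\\
\|H_I-\E H_I\|_*&\le C\lambda^{1/2}\sup_{J\subset I}\|H_J\|_*+C\lambda\jb{|I|}^{1/3}.
\end{align*}
For $I=[0,t]$ the same inequalities hold for the uniform norms $\|G\|_{400}$ and $\|H\|_{200}$, with suprema over all durations up to $t$.
\end{proposition}

\begin{proof}
Let $I=[s,t]$. The Clark-Ocone formula \cite{Nua} and the inequalities of Burkholder and Minkowski give
\begin{equation}\label{co}
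[F-\E F]_s^2\le C\int_0^t\!\!\int[\E_rD_{r,z}F]_s^2\dd z\dd r ,
\end{equation}
and the same holds for $L^q$ norms with $q\ge2$.

Let $J=[a,b]$. The derivative $D_{r,z}\Phi^k_J$ vanishes for $r>b$ and equals $\Phi_J^{k+1}(\cdot,G_{r,a}\varrho_z)$ for $r<a$. For $r\in J$ it is the $k$-th derivative of $G_{r,b}\varrho_z$ with respect to $\phi(a)$. In both non-trivial cases a new \emph{noise leg} is attached to a factor which begins at time $\max\{r,a\}$.

\emph{Decomposition.} Partition $I$ into cells whose lengths are comparable to $1+\mathrm{dist}(\cdot,\partial I)$, using a single cell if $|I|\le4$. There are boundedly many cells of each dyadic size. Expand $G_I$ or $H_I$ by the chain rule. We estimate the terms in which $D_{r,z}$ falls on a given cell $J=[a,b]$, and put $\sigma=\jb{|J|}$.

Call $J$ early if its midpoint lies in the first half of $I$, and late otherwise. For early $J$, the \emph{short part} of $I$ runs from $s$ to the end of the next cell. For late $J$, it runs from the beginning of the previous cell to $t$. The short part has length $O(\sigma)$, and the remaining \emph{long part} may be empty.

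Each term is an integral over intermediate points of a product $\mathcal LXY$. The factor $\mathcal L$ belongs to the long part and is $G$, $G\otimes G$ or $H$. The factor $X$ contains the short part before time $\max\{r,a\}$. The factor $Y$ contains the rest of the short part and the noise leg.

\emph{Reduction to deterministic kernels.} If $J$ is early and the long part begins at $b'$, we first replace $\mathcal L$ by $\E_{b'}\mathcal L$. In all cases
\[
[\E_r(\mathcal LXY)]_s\le[\mathcal LX]_s\;\big\|(\E_rY^2)^{1/2}\big\|_{L^\infty(\Omega)} .
\]
All factors of $Y$ begin at time $r$ or later, so the last norm is bounded by uniform majorants.

For late $J$, conditioning at the end of the long part bounds $[\mathcal LX]_s$ by $[\mathcal L]_s$ times the uniform majorant of $X$. For early $J$, H\"older's inequality bounds it by $\|\E_{b'}\mathcal L\|_{L^{200}}\le[\mathcal L]_{b'}$ times the uniform $L^{200}$ majorant of $X$. The argument for the uniform norms is the same, except that $\E_{b'}\mathcal L$ is bounded deterministically.

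If $J$ touches $\partial I$ and $r\in J$, we do not split at time $r$. Instead we treat the differentiated factor as part of $X$. This is possible because it has all moments by Lemma~\ref{short}.

Let $B_{r,z}$ be the resulting majorant of the component of the short part which carries the noise leg. Any other component costs a factor $\preceq1$ at duration $\sigma$. We claim that
\begin{equation}\label{cell}
\Big\|\Big(\iint B_{r,z}^2\dd z\dd r\Big)^{1/2}\Big\|\preceq\ell(\sigma)^j\sigma^{-3/4},
\end{equation}
where $j=2$ if the branching of $H_I$ lies in the short part, and $j=1$ otherwise.

\emph{Proof of \eqref{cell}.} For $r<a$, Proposition~\ref{alg}(2) bounds the $L^2(\mathrm dz)$ norm of the noise leg by $\preceq\jb{a-r}^{-5/4}$ at every point. By Minkowski's inequality this settles the range $r<a-\sigma$. If $J$ touches $\partial I$ it settles all $r<a$, and Lemma~\ref{short} covers $r\in J$.

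It remains to treat an interior cell and $a-\sigma\le r\le b$. Bisect both neighbours of $J$. There is at most one branching, so on each side one of the halves contains only factors $G$. Everything outside these two halves can be taken out of the $L^2$ norm by Minkowski's inequality. What is left has the form
\[
Q_r(x;y,z)=\int\Gamma(x;x')\,K_r(x';y',z)\prod_{i=1}^{k}\Gamma(y'_i;y_i)\dd x'\dd y',\qquad k\in\{1,2\}.
\]
The kernels $\Gamma$ are majorants of $G$ with durations comparable to $\sigma$. The kernel $K_r$, including its noise leg, has mass $\preceq\ell(\sigma)^k$.

Transport all points to a common time with the maps $S$, and let $\omega$ be the weight for the duration of $Q_r$. Then
\[
\omega(x-y_i)\le\omega(x-x')\,\omega(x'-y_i')\,\omega(y_i'-y_i).
\]
By Lemma~\ref{unif} and \eqref{eta}, any fixed power of these weights can be absorbed into $\Gamma$ and $K_r$. For two legs we use $\omega'\omega''\le(\omega')^2+(\omega'')^2$. Hence
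\[
Q_r(x;y,z)\preceq(\tilde\Gamma*\tilde K_r)(x-z)\prod_{i=1}^k\sigma^{-D/2}\omega(x-y_i)^{-2},
\]
where $\int\tilde\Gamma\preceq1$, $\|\tilde\Gamma\|_\infty\preceq\sigma^{-D/2}$ and $\int\tilde K_r\preceq\ell(\sigma)^k$. The first factor has $L^2(\mathrm dz)$ norm $\preceq\ell(\sigma)^k\sigma^{-D/4}$. The product is independent of $r$ and has norm $\preceq1$. The integration in $r$ costs $\sigma^{1/2}$. Since $D\ge5$, this proves \eqref{cell}.

\emph{Summation.} For $j=1$ the bounds \eqref{cell} sum over the cells to at most $C\lambda^{1/2}$. They multiply the norm of the long part, which is $G$ for $G_I$ and $H$ for $H_I$. For $j=2$ the long part contains only factors $G$, which we estimate by Lemma~\ref{unif}. These terms sum to $\preceq\lambda\jb{|I|}^{1/4}$.
\end{proof}

\begin{lemma}\label{sync}
One has $\|\rg\phi(t)\|_{400}\le C$. Let $w=\phi-\rg\phi$, where $\phi$ is driven by the same noise.
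\begin{enumerate}
\item If $\phi$ starts at time $0$ and $|h|\le h_t$, then $\|w(t)-\E w(t)\|_{400}\le C\lambda^{1/2}/\ell(t)$. In particular $\|w(t)\|_{400}\le7/\ell(t)$.
\item If $\phi$ starts from zero at time $s$ and $h=0$, then $\|w(t)\|_{400}\le C\jb{t-s}^{-0.7}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\E\rg\phi=0$, the first bound follows from \eqref{co}, \eqref{mal} and Proposition~\ref{alg}(2).

Put $\nu(r)=\|w(r)\|_{400}$. After the starting time of $\phi$ we have $D_{r,z}w(t)=(G_{r,t}-\rg G_{r,t})\varrho_z$. We can estimate the two terms separately. Alternatively we can interpolate linearly between the two data at time $r$ and between the two fields. By Lemma~\ref{unif} this gives
\[
\int\|\E_rD_{r,z}w(t,x)\|_{L^{400}}^2\dd z\le C\jb{t-r}^{-2.4}\min\big\{1,\ \lambda(t-r)\big(\nu(r)+|h|(t-r)\big)^2\big\}.
\]

In case (1) let $A=\sup_{r\le t}\ell(r)\nu(r)$, which is finite. The minimum is at most $C(1+A)^2\min\{1,(t-r)/r\}$. The integral over $r$ is therefore at most $C(1+A)^2/t=C\lambda(1+A)^2/\ell(t)^2$. The same holds at earlier times, so $A\le6+C\lambda^{1/2}(1+A)$, and (1) follows.

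In case (2) we have $\E w=0$. Including the noise before time $s$,
\[
\nu(t)^2\le C\jb{t-s}^{-1.4}+C\lambda\int_s^t\jb{t-r}^{-1.4}\nu(r)^2\dd r .
\]
For small $\lambda$ this implies (2).
\end{proof}

\subsection{The solution with zero data}\label{s3}

For $I=[s,t]$ define
\[
N_I(f_1,f_2,f_3)=6\lambda\int_s^t\rg G_{u,t}\big[\rg G_{s,u}f_1\,\rg G_{s,u}f_2\,\rg G_{s,u}f_3\big]\dd u .
\]

\begin{proposition}\label{zero}
For all $I\subset[0,T]$ and all $s+t\le T$,
\begin{gather}
\|R_t\|\le C,\qquad\|\rg G_I-R_{|I|}\|_{100}\le C\lambda^{1/2},\qquad|n(s+t)-n(s)n(t)|\le C\lambda^{1/2},\label{z1}\\
\|\rg H_I\|_{100}\le C\lambda\jb{|I|}^{1/3},\qquad\|\rg\Phi^3_I+N_I\|_{10}\le C\lambda^2|I| .\label{z2}
\end{gather}
\end{proposition}

\begin{proof}
Let $K_0=\max\{8d+7,\,2\sup_t\|P_t\|\}$, and take $L$ from Lemma~\ref{clt} with $A=2K_0$. Suppose that $\|\E\rg G_I\|\le K_0$ whenever $|I|\le\sigma$. By \eqref{fk} this is true for $\sigma=L$. We extend it to $2\sigma$.

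Proposition~\ref{conc} gives $\|\rg G_I\|_*\le C$ for $|I|\le\sigma$. By composition, $\|\E\rg G_I\|\le C$ for $|I|\le2\sigma$. A second application of Proposition~\ref{conc} gives $\|\rg G_I-\E\rg G_I\|_{100}\le C\lambda^{1/2}$ for these $I$.

Let $I=[s,t]$ with $|I|\le2\sigma$, and let $G$ belong to the solution started from zero at time $s$. It obeys the same bounds, and $\E G_I=R_{|I|}$. Cut $I$ at the times $s+2^i$, $i\ge0$. On the piece $J$ with index $i$, Lemmas~\ref{unif} and~\ref{sync}(2) give $\|\rg G_J-G_J\|_{100}\preceq\ell(2^i)2^{-0.7i}$. These bounds are summable. The identity
\begin{equation}\label{tele}
G_I-\rg G_I=\sum_J\rg G_{>J}\,(G_J-\rg G_J)\,G_{<J}
\end{equation}
now yields $\|\E\rg G_I-R_{|I|}\|\le C\lambda^{1/2}$. This proves the second estimate in \eqref{z1} up to duration $2\sigma$, and the third follows by composition.

If $\sigma<|I|\le2\sigma$, repeated composition shows that $\E\rg G_I$ and $R_{|I|/L}^{\star L}$ differ by at most $C_L\lambda^{1/2}$ in norm. By (M$_T$), the even kernel $R_{|I|/L}$ has mass at least $1/2$, and its $L$-th power has mass at most $2$. Lemma~\ref{clt} gives
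\[
\|\E\rg G_I\|\le2(4d+3)+C_L\lambda^{1/2}\le K_0 .
\]
This completes the induction and proves \eqref{z1}.

The symmetry $\phi\mapsto-\phi$ and \eqref{H} imply $\E\rg H_I=0$. The first estimate in \eqref{z2} therefore follows from Proposition~\ref{conc} by absorbing the supremum.

Formula \eqref{dyad} also holds for $\rg\Phi^3_I+N_I$, with $\rg\Phi^3_J+N_J$ in the last generation. By differentiation of \eqref{H}, this term is a sum of integrals $-6\lambda\int\rg G[\rg\phi\,\rg H\,\rg G]\dd u$, so its norm is $O(\lambda^2|J|)$. In the other generations $\mathcal C^3_J$ contains two factors $\rg H$ and has norm $O(\lambda^2|J|^{2/3})$. The sum over all $J$ is $O(\lambda^2|I|)$.
\end{proof}

\subsection{General data}\label{s4}

\begin{proposition}\label{gen}
Let $\tau\le T$, and suppose that $\vartheta=\lambda^{1/2}+\tau^{-1/10}$ is sufficiently small compared with $\delta$. The following holds for all data at time $0$, all $|h|\le h_\tau$ and all $I=[s,t]\subset[\tau/3,\tau]$.
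\begin{enumerate}
\item $G_I$ has an $L^2$ majorant $K$ with $\|K\|\le C$ and $\int K\le n(|I|)+C\vartheta$. Moreover $\E G_I1\ge n(|I|)-C\vartheta-C|I|/\tau$.
\item $\|H_I\|_2\le C\ell(\tau)$.
\item For constant data, $u=\E\phi$ does not depend on $x$, and
\[
\Big|u(t)-u(s)-\int_s^t(h-\lambda u^3)\dd r\Big|\le\frac{C\delta}{\ell(\tau)} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\sigma=\tau^{3/4}$ and $\theta=(\sigma/\tau)^{1/2}=\tau^{-1/8}$. Partition $I$ into at most $\theta^{-2}$ intervals $J=[a,b]$ of length at most $\sigma$. For $w=\phi(a)-\rg\phi(a)$, Lemma~\ref{sync} gives $\ell(\sigma)\|w\|_{400}\le C\theta$. Also $\ell(\sigma)\sigma|h|\le8\theta^3$. By Taylor's formula, for $k=0,1,2$,
\begin{equation}\label{taylor}
\Phi^k_J=\sum_{j=0}^{3-k}\frac1{j!}\rg\Phi_J^{k+j}(\,\cdot\,,w^{\otimes j})+\mathbf 1_{k=0}\,h\int_a^b\rg G_{r,b}1\dd r+\mathcal R^k_J .
\end{equation}
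The remainder contains derivatives at $\F_a$-measurable data, so Lemma~\ref{unif} gives $\|\mathcal R_J^k\|_{10}\preceq\ell(\sigma)^{k-1}\theta^{4-k}$. Note also that
\[
\lambda\sigma^{1/3}/\ell(\tau)=\lambda^{1/2}\theta^2 .
\]

(1) For $k=1$, formulae \eqref{taylor} and \eqref{z2} give
\[
G_J-\rg G_J=-\tfrac12N_J(\,\cdot\,,w,w)+\mathcal E_J,\qquad\|\mathcal E_J\|_5\le C\vartheta\theta^2 .
\]
The kernel $N_J(\cdot,w,w)$ is non-negative for every realisation of the noise. Hence \eqref{tele} implies
\[
0\le G_I\le\rg G_I+\sum_J\rg G_{>J}\,|\mathcal E_J|\,G_{<J}.
\]
Let $g$ be the supremum of $\|G_I\|_*$ over $I\subset[\tau/3,\tau]$, which is finite by Lemma~\ref{unif}. The last sum has $\|\cdot\|_2$ at most $C\vartheta(1+g)$. Together with \eqref{z1} and Proposition~\ref{conc} this gives $g\le C+C\vartheta g$, so $g\le C$. The majorant in (1) now follows from \eqref{z1}. The lower bound follows in the same way, since $\|N_J(\cdot,w,w)\|_5\le C|J|/\tau$.

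(2) For $k=2$ we obtain $\|H_J\|_5\le C\theta^2\ell(\tau)$. It remains to sum the chain rule
\begin{equation}\label{chain}
H_I=\sum_JG_{>J}\,H_J(G_{<J}\,\cdot\,,G_{<J}\,\cdot\,).
\end{equation}

(3) By \eqref{z1} and (M$_T$), we have $\rg G1=1+O(\delta)$ in $L^{100}$ on every interval. By Lemma~\ref{sync}, $w=u(a)+O(\delta/\ell(\tau))$ in $L^{400}$. The case $k=0$ therefore reads, in $L^5$,
\[
\phi(b)-\rg\phi(b)=\rg G_Jw+|J|\big(h-\lambda u(a)^3\big)+O\big(\delta\theta^2/\ell(\tau)\big).
\]
Apply $\rg G_{>J}$, sum over $J$ and take expectations. This proves (3) with a Riemann sum in place of the integral. The same formula on subintervals shows that $u$ oscillates by $O(\delta/\ell(\tau))$ on each $J$. So the sum may be replaced by the integral.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Let $c_0/\mu<t\le T$ and $t_j=2^{-j}t$. Let $N$ be the first index with $t_N\le c_0/\mu$, and put $I_j=[t_{j+1},t_j]$ for $j<N$. Apply Proposition~\ref{gen}(1) with starting time $t_{j+2}$ and $\tau=3t_j/4$. It gives kernels $K_j$ with
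\[
\E_{t_{j+2}}G_{I_j}(x;y)^2\le K_j(x;y)^2,\qquad\|K_j\|\le C,\qquad\int K_j\le1+2\delta .
\]
Separate the even and odd indices by the Cauchy-Schwarz inequality, and then condition successively. This yields
\begin{equation}\label{inter}
\E\prod_jG_{I_j}(x_j;x_{j+1})\le\prod_jK_j(x_j;x_{j+1}).
\end{equation}
On $[0,t_N]$ we use \eqref{fk}. Proposition~\ref{alg}(3) then gives $\|G_{0,t}\|_1\le C(1+2\delta)^N\le Ct^{3\delta}$. The uniform version of Proposition~\ref{conc} improves this to $\|G_{0,t}\|_{400}\le Ct^{3\delta}$.

Next apply \eqref{chain} to the same partition. Proposition~\ref{gen}(2) and Lemma~\ref{short} give $\|H_{0,t}\|_1\le C\ell(t)t^{9\delta}$. By Proposition~\ref{conc} the same bound holds for $\|H_{0,t}\|_{200}$. If $9\delta<\eps$ and $\mu$ is small, these are the first two inequalities of (H$_T$).

For the third it suffices, by comparison, to consider constant data. Let $U$ solve
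\begin{equation}\label{ode}
\dot U=h-\lambda U^3,\qquad U(t/2)=u(t/2).
\end{equation}
Proposition~\ref{gen}(3) and Gronwall's inequality give
\begin{equation}\label{shadow}
|u(t)-U(t)|\le C\delta/\ell(t).
\end{equation}
The function $v(r)=\ell(r)U(r)$ satisfies $r\dot v=v/2-v^3+hr\ell(r)$, with $|hr\ell(r)|\le8$ and $|v(t/2)|\le4$. Thus $r\frac{\mathrm d}{\mathrm dr}|v|\le-17$ as long as $|v|\ge3$, which forces $|v(t)|\le3$. Hence $\ell(t)|u(t)|\le3+C\delta\le4$.
\end{proof}

From now on, all results of subsections~\ref{s1}--\ref{s4} are available under (M$_T$) alone.

\subsection{Choice of the critical parameter}\label{s5}

\begin{lemma}\label{dm}
If \textup{(M$_T$)} holds, then for $t\le T$
\[
|\partial_m\log n(t)-t|\le C\lambda t,\qquad\Big|\log n(t)-\frac tT\log n(T)\Big|\le C\lambda^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $U_I=\partial_m\Phi_I$ and $V_I=\partial_mG_I$, where $I=[s,t]$ and the derivatives are taken at the fixed datum $\rg\phi(s)$. Then $U_I=\int_I\rg G_{r,t}\rg\phi(r)\dd r$. Hence $\E U_I=0$ by symmetry, and $\|U_I\|_{80}\le C|I|$. Put
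\[
A=\sup_{I\subset[0,T]}\jb{|I|}^{-1/2}\|U_I\|_2<\infty .
\]
By interpolation, $\|U_I\|_{12/5}\le C(1+A)\jb{|I|}^{0.6}$.

Let $W_I=V_I-|I|\rg G_I$, and let $I^-$ and $I^+$ be the halves of $I$. The chain rule gives
\[
W_I=W_{I^+}\rg G_{I^-}+\rg G_{I^+}W_{I^-}+\rg H_{I^+}(\rg G_{I^-}\,\cdot\,,U_{I^-}).
\]
For $|I|\le1$, Duhamel's formula $W_I=-6\lambda\int\rg G[\rg\phi\,U\,\rg G\,\cdot\,]\dd r$ shows that $W_I=O(\lambda|I|)$. We sum over dyadic intervals as in \eqref{dyad}. Since $1/3+0.6<1$,
\begin{equation}\label{W}
\|W_I\|_2\le C\lambda(1+A)|I| .
\end{equation}

The derivative $D_{r,z}U_I$ equals $V_{r,t}\varrho_z+\rg H_{r,t}(U_{s,r},\varrho_z)$ for $r\in I$, and $V_I\rg G_{r,s}\varrho_z$ for $r<s$. Under $\E_r$ we bound $\rg H_{r,t}$ and $\rg G_{r,s}$ by their uniform majorants. Then \eqref{co} gives
\begin{align*}
\|U_I\|_2^2&\le C(1+\lambda A)^2\int_0^\infty\frac{\min\{r,|I|\}^2}{\jb r^{2.4}}\dd r+CA^2\jb{|I|}\int_0^\infty\frac{\lambda r}{\jb r^{2.4}}\dd r\\
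&\le C(1+\lambda A^2)\jb{|I|} .
\end{align*}
Therefore $A\le C$. As $\partial_mn(t)=\E V_{0,t}1$, the first claim follows from \eqref{W}.

The second claim is a stability property of additive functions, cf.\ \cite{Hy}. Let $e(t)=\log n(t)-(t/T)\log n(T)$. By \eqref{z1}, $|e(s+t)-e(s)-e(t)|\le\kappa:=C\lambda^{1/2}$. Thus $2|e(t)|\le\max|e|+\kappa$ for $t\le T/2$. Since $e(T)=0$, also $|e(t)|\le|e(T-t)|+\kappa$. Together these give $\max|e|\le3\kappa$.
\end{proof}

We now write $n_m$ for $n$. It is continuous in $(m,t)$. Let $m$ range over a fixed small interval $[-m_0,m_0]$. Lemma~\ref{dm} has the following consequence:
\begin{equation}\label{open}
\text{if (M$_T$) holds and }|\log n_m(T)|\le\delta/2,\text{ then it holds near }(m,T).
\end{equation}

Consider the set of $T\ge1$ for which some $m$ satisfies both (M$_T$) and $n_m(T)=1$. For $t\le1$, the Feynman-Kac formula and Jensen's inequality give $\log n_m(t)=mt+O(\lambda t)$. So the set contains $T=1$. It is closed by compactness.

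For any such pair $(m,T)$, Lemma~\ref{dm} gives $|\log n_m|\le C\lambda^{1/2}$ on $[0,T]$. In particular $|m|\le C\lambda^{1/2}<m_0$. By \eqref{open} and $\partial_m\log n_m(T)>0$, the set is also open. Hence it equals $[1,\infty)$.

Let $m_c$ be a limit point of the corresponding values of $m$ as $T\to\infty$. Then
\begin{equation}\label{mc}
|\log n_{m_c}(t)|\le C\lambda^{1/2}\qquad\text{for all }t>0 .
\end{equation}

\subsection{Completion of the proof of Theorem~\ref{crit}}\label{s6}

By \eqref{mc}, condition (M$_T$) holds at $m_c$ for every $T$. Proposition~\ref{zero} gives the bound on $R_t$, and Proposition~\ref{main} gives the upper bound in \eqref{decay}.

The lower bound holds for $t\le c_0/\mu$ by Lemma~\ref{short}. For $h=0$, equation \eqref{ode} maps the value $1/(2\ell(t/2))$ at time $t/2$ to $1/(\sqrt3\,\ell(t))$ at time $t$. Since $1/\sqrt3-C\delta>1/2$, estimate \eqref{shadow} carries the lower bound from $t/2$ to $t$.

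For \eqref{iso} put $u_*=(h/\lambda)^{1/3}$, $t_*=(\lambda h^2)^{-1/3}$ and $T=4t_*$. Then $h=h_T$ and $4/\ell(T)=2u_*$, so (H$_T$) gives the upper bound at time $T$.

In the units $u_*$ and $t_*$, equation \eqref{ode} becomes $\dot y=1-y^3$ on an interval of length $2$. Every solution is non-negative after time $\int_0^\infty(1+y^3)^{-1}\dd y\le3/2$, and thus exceeds $0.4$ at time $2$. As $T\ge4\lambda^{-1/3}$ is large, \eqref{shadow} applies and gives $u(T)\ge u_*/3$ for all constant data. The comparison principle extends this to all data. The Markov property extends both bounds to all $t\ge T$. \qed

\section{The near-critical case}

We now let $m$ vary and put $h=0$. By \eqref{mal}, the susceptibility at time $t$ is
\[
\chi(t,x)=\partial_h\E\phi(t,x)\big|_{h=0}=\int_0^t\E\,G_{s,t}1(x)\dd s .
\]

\begin{theorem}\label{near}
In the setting of Theorem~\ref{crit} there are $c,C>0$, independent of $\lambda$, such that the following holds for $0<|m-m_c|\le c$. The bounds \eqref{decay} are valid for $t\le c/|m-m_c|$, and
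\begin{equation}\label{beta}
\lim_{t\to\infty}M(t)\le C\big(|m-m_c|/\lambda\big)^{1/2}.
\end{equation}
If $m<m_c$, then $\limsup_{t\to\infty}t^{-1}\log M(t)\le-c\,(m_c-m)$, and for all initial data and all $x$
\begin{equation}\label{gamma}
\frac c{m_c-m}\le\liminf_{t\to\infty}\chi(t,x)\le\limsup_{t\to\infty}\chi(t,x)\le\frac C{m_c-m}.
\end{equation}
\end{theorem}

Times up to the order $|m-m_c|^{-1}$ are treated in subsection~\ref{s41}, and later times in subsection~\ref{s42}. The number $\delta$ is now fixed, and the constants of the theorem depend on it.

\subsection{The critical window}\label{s41}

Put $T=\delta/(3|m-m_c|)$, and move the parameter from $m_c$ to $m$. As long as (M$_T$) holds, \eqref{mc} and Lemma~\ref{dm} give
\[
|\log n(T)|\le\delta/3+C\lambda^{1/2}\le\delta/2 .
\]
By \eqref{open}, condition (M$_T$) therefore holds along the whole segment, and
\begin{equation}\label{nm}
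\log n_m(t)=(m-m_c)t+O(\lambda^{1/2})\qquad\text{for }t\le T .
\end{equation}
The proof of \eqref{decay} thus applies for $t\le T$. Since $M$ is non-increasing, \eqref{beta} follows.

\subsection{Exponential relaxation and the susceptibility}\label{s42}

Let $m<m_c$. If $\lambda$ and $m_c-m$ are small, then $\vartheta=\lambda^{1/2}+T^{-1/10}$ is much smaller than $\delta$.

Consider any interval $I$ of length $2T/3$ after time $T$, and condition at the time $T/3$ before its beginning. By Proposition~\ref{gen}(1) and \eqref{nm}, $G_I$ has a conditional $L^2$ majorant of mass at most
\[
e^{-2\delta/9}+C\vartheta\le e^{-\delta/5}.
\]
For shorter intervals the mass is at most $2$. Cut $[s,t]$ into such intervals and argue as in \eqref{inter}. For $s\ge T$ this shows that $\E G_{s,t}$ has a majorant, independent of the data, of mass at most
\[
C\exp\big(-c(m_c-m)(t-s)\big).
\]
By \eqref{fk} the same holds for $s<T$, with a constant that depends on $T$. The contribution of these $s$ to $\chi$ vanishes as $t\to\infty$. Integration over $s$ gives the upper bound in \eqref{gamma}.

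To estimate $M$, write $\E\phi(t)=\E(\phi(t)-\rg\phi(t))$ and interpolate linearly between $\rg\phi(1)$ and $\phi(1)$. Their difference has moments bounded uniformly in the data, by Lemma~\ref{sync}. Hence $M$ decays at the same exponential rate.

Finally let $t\ge T$ and $t-s\le cT$. Proposition~\ref{gen}(1) with starting time $t-T$ gives $\E G_{s,t}1\ge1/2$. So $\chi(t,x)\ge cT/2$, which is the lower bound in \eqref{gamma}. \qed

\section{Conclusion}

For weak coupling and $d\ge3$, the sheared Ginzburg-Landau equation has a critical point at which the susceptibility, the critical isotherm and the relaxation of the magnetisation follow the mean-field laws. The shear helps through the volume $t^{(d+2)/2}$ over which the response spreads. This makes the influence \eqref{cell} of the noise summable over the scales.

Several questions remain open. We have not proved a lower bound matching \eqref{beta}, and in particular not that the magnetisation stays positive for $m>m_c$. This would require control of large droplets of the opposite phase. The anisotropic length scales are determined only up to factors $t^{C\eps}$, and we do not identify a scaling limit. Strong coupling is not covered. In dimension two the sum of the bounds \eqref{cell} diverges, which agrees with the prediction that $d=2$ is the upper critical dimension under shear.

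\section{Appendix: Proofs of Lemmas~\ref{clt} and~\ref{short}}

\begin{proof}[Proof of Lemma~\ref{clt}]
Let $L$ be even. The kernel $F=f^{\star L}$ is the density of $\sum_{j=0}^{L-1}S_{j\sigma}X_j$, where the $X_j$ are independent with density $f$.

\emph{The weighted mass.} Fix $i$ and put $Y_j=\sqrt d\,(L\sigma)^{-\eps}e_i\cdot\eta_{L\sigma}S_{j\sigma}X_j$. By \eqref{eta}, $|Y_j|\le CL^{-1/2-\eps}\log\omega_\sigma(X_j)$. Since $f$ is even,
\[
\E e^{\pm Y_j}=\E\cosh Y_j\le1+CAL^{-1-2\eps}.
\]
For large $L$ the product over $j$ is at most $2$. As $e^{|z|}\le\sum_{i,\pm}e^{\pm\sqrt d\,z_i}$, we obtain $\int\omega_{L\sigma}F\le4d$.

\emph{The marginals.} Let $g\le B$ be a probability density on $\R^p$, and put $\psi_g=(1-|\hat g|^2)^{1/2}$. For independent samples $X,X'$ of $g$ we have $\sqrt2\,\psi_g(k)=\|e^{ik\cdot(X-X')}-1\|_{L^2}$. Hence $\psi_g$ is even and subadditive. Plancherel's theorem gives $|\{\psi_g\le1/2\}|\le CB$. This set contains the sum of $\lfloor1/(2\theta)\rfloor$ copies of $\{\psi_g\le\theta\}$. By the Brunn-Minkowski inequality,
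\begin{equation}\label{level}
|\{\psi_g\le\theta\}|\le CB\theta^p\qquad\text{for }0<\theta\le1/2 .
\end{equation}
Use $|\hat g|^L\le e^{-L\psi_g^2/2}$ where $\psi_g\le1/2$, and Plancherel's theorem elsewhere. This gives $\|g^{*L}\|_\infty\le CBL^{-p/2}$.

The marginals of $f$ are bounded by $B_2=A\sigma^{\eps-1/2}$ and $B_\perp=A\sigma^{\eps-(d-1)/2}$. Each marginal of $F$ therefore contributes at most $CAL^{-\eps}\le1$ to $\|F\|$.

\emph{The supremum.} Let $\psi=\psi_f$ and
\[
\Psi(k)^2=\frac1L\sum_{j=0}^{L-1}\psi(k+j\sigma k_1e_2)^2,\qquad\text{so that}\quad|\hat F|\le e^{-L\Psi^2/2}.
\]
Suppose that $\Psi(k)\le\theta\le1/4$. Pairing $j$ with $j+L/2$ gives $\psi(\frac12L\sigma k_1e_2)\le2\theta$. By \eqref{level}, this confines $k_1$ to a set of measure $CB_2\theta/(L\sigma)$. Two such points $k,k'$ with $k_1=k_1'$ satisfy $\psi(k-k')\le2\theta$. For given $k_1$, this confines $k_\perp$ to a set of measure $CB_\perp\theta^{d-1}$.

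Where $\Psi>1/4$, we keep two factors of $\hat F$ for the Cauchy-Schwarz inequality and bound the product of the others by $Ce^{-cL}$. Altogether
\[
\|F\|_\infty\le\frac{CB_2B_\perp}{L^{d/2+1}\sigma}+Ce^{-cL}\|f\|_\infty .
\]
The contribution to $\|F\|$ is at most $CA^2L^{-2\eps}+CAL^{D/2}e^{-cL}$, which is at most $1$ for large $L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{short}]
For $t\le c_0/\mu$ we have $G\le2P$ by \eqref{fk}. Thus $|D_{r,z}\phi(t)|\le2P_{t-r}|\varrho_z|$, and the right-hand side has bounded $L^2(\mathrm dr\,\mathrm dz)$ norm at every point. By \eqref{co}, $\|\phi(t)-\E\phi(t)\|_q\le C_q$.

For constant data $\Lambda$ the mean therefore obeys $\dot u=mu+h-\lambda u^3+O(\lambda(1+|u|))$. The function $v=\ell u$ starts at $0$ and satisfies
\[
t\dot v=v/2-v^3+ht\ell(t)+O\big(c_0(1+|v|)\big).
\]
For small $c_0$ it cannot leave $[-4,4]$. By comparison and approximation, $|\E\phi|\le4/\ell$ for all data.

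Let $h=0$ and $\Lambda\to\infty$. Then $v\to1/\sqrt3$ at the time $1/(\lambda\Lambda^2)$, which tends to zero. Afterwards $v$ cannot cross the level $1/2$ downwards. This proves the lower bound on $M$.

We have shown that $\|\phi(t)\|_q\le C_q/\ell(t)$. Repeated differentiation of \eqref{H} represents $\Phi^k$ as a finite sum of time integrals of trees with edges $G$. A vertex with two incoming edges carries the factor $-6\lambda\phi$, and contributes $C\lambda\int_0^t\ell(r)^{-1}\dd r\le C\ell(t)$. A vertex with three incoming edges carries the factor $-6\lambda$, and contributes $C\ell(t)^2$. Proposition~\ref{alg}(1) gives the bound on $\Phi^k$.

The derivative $D_{r,z}\Phi^k$ is a sum of such trees with one further incoming edge $D_{r,z}\phi$. The last estimate follows from the deterministic bound on this edge and Minkowski's inequality.
\end{proof}

\end{document}
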